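\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
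\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dep}{\operatorname{dep}}

\title{Nonlinear diophantine inequalities in few primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In its usual form, the circle method needs $2m+1$ prime variables to solve $m$ simultaneous additive inequalities. We show that $m+2$ primes suffice for a large class of nonlinear systems. If a suitably curved surface in $\R^{m+2}$ is dilated by $N$, then at least the expected number of points with prime coordinates lie within $N^{-\eta}$ of it, for every $\eta<1/(2m+1)$.

As an application, Tolev's pair of inequalities, previously solved only in five or more primes, is soluble in four primes for all exponents between $1$ and $6/5$. We also solve the inequality $|p_1^c+p_2^c+p_3^c-R|<\varepsilon$ and the equation $\lfloor p_1^c\rfloor+\lfloor p_2^c\rfloor+\lfloor p_3^c\rfloor=r$ for all $1<c<4/3$. The previous ranges were $c<6/5$ and $c<3581/3106$ respectively.
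\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

When the exponent in the Waring--Goldbach problem is not an integer, the natural object of study is an inequality. Let $c_1,\dots,c_m>1$ be distinct, and let $R_1,\dots,R_m$ be large real numbers. One asks whether the system
\begin{equation}
\label{eq:system}
|p_1^{c_r}+\dots+p_s^{c_r}-R_r|<\varepsilon\qquad(1\leqslant r\leqslant m)
\end{equation}
has a solution in primes, given that it has a non-singular solution in positive reals. There are two measures of progress: how small one can take $s$, and how large one can take the exponents.

In this paper we improve on both, by a method which makes no use of the additive shape of (\ref{eq:system}). Our main result (Theorem \ref{thm:main}) counts points with prime coordinates near a general curved surface. Its statement requires a non-degeneracy condition, which we introduce in Section \ref{sec:main}. The present section describes its consequences, of which the following is the quickest to state.

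\begin{Corollary}[Three integer parts]
\label{cor:equation}
Let $1<c<4/3$. Then every sufficiently large integer $r$ has $\gg r^{3/c-1}(\log r)^{-3}$ representations
\begin{equation}
\label{eq:equation}
r=\lfloor p_1^c\rfloor+\lfloor p_2^c\rfloor+\lfloor p_3^c\rfloor
\end{equation}
with $p_1,p_2,p_3$ prime.
\end{Corollary}

\subsection{Classical results}
The case $m=1$ of (\ref{eq:system}) was introduced by Piatetski-Shapiro \cite{PS52}. Tolev \cite{To92} proved that three primes suffice when $c<15/14$. This range has been enlarged many times, in recent years to $10/9$ by Baker and Weingartner \cite{BW14}, to $43/36$ by Cai \cite{Ca18}, and to $6/5$ by Baker \cite{Ba21}. Equation (\ref{eq:equation}) was first solved by Laporta and Tolev \cite{LT95}, for $c<17/16$. The best previous range that we know of is Baker's $c<3581/3106=1.1529\ldots$. A full history of both problems is given in \cite{Ba21}.

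The case $m=2$ was first treated by Tolev \cite{To95}, using five primes and exponents below $35/34$. Zhai \cite{Zh00} reached $25/24$, and Zhang, Li, Long and Yang reached $39/37$ (see \cite{LLZS25}). With six primes, Long, Li, Zhang and Sun \cite{LLZS25} allow exponents below $79/71$, and Dong and Wang \cite{DW26} treat seven or more primes. We know of no result in four primes, for any pair of exponents.

All of these works use Fourier inversion, and this explains the number five. When the exponents are close to $1$ and the primes have size $N$, the expected number of solutions to (\ref{eq:system}) is a little less than $N^{s-m}$. The mean of the $s^{th}$ power of the absolute value of the exponential sum is at least about $N^{s/2}$. So an argument that takes absolute values on the minor arcs requires $s\geqslant 2m+1$.

For \emph{linear} systems this barrier has been overcome. Green, Tao and Ziegler \cite{GT10,GTZ12} counted prime solutions to non-degenerate systems of $m$ linear equations in $m+2$ variables. The technique of bounding the weighted number of solutions to an inequality by Gowers norms is due to Walker \cite{Wa20}. He used it in \cite{Wa21} to treat $m$ linear inequalities in $m+2$ primes, with algebraic coefficients and a fixed tolerance. The system (\ref{eq:system}) differs in two respects. It defines a curved variety, and it asks for points within a distance of that variety which is a negative power of $N$.

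\subsection{Notation}
The letter $p$ always denotes a prime. We put $\Lambda'(n)=\log n$ if $n$ is prime, and $\Lambda'(n)=0$ otherwise. We write $[n]=\{1,\dots,n\}$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. For a vector, $|\bx|$ is the supremum norm. For a function $f$ of one variable, we abbreviate $\prod_l f(x_l)$ to $f^{\otimes}(\bx)$. A \emph{box} is a product of bounded intervals, which need not be open or closed. If $\mu$ is a probability measure on $\Z$, then $\widehat\mu(\theta)=\sum_n\mu(n)e(n\theta)$.

Asymptotic notation refers to the limit $N\to\infty$, and $N^{-\Omega(1)}$ means $N^{-\beta}$ for some fixed $\beta>0$. Implied constants may depend on the fixed data of the statement being proved. In the proof of Theorem \ref{thm:main} these are $m$, $\eta$, $F$ and $\cB$.

\subsection{The main corollaries}
We begin with one inequality in three primes.

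\begin{Corollary}[One inequality in three primes]
\label{cor:ternary}
Let $c>1$ and $\varepsilon>0$, and suppose that $R^{1-4/(3c)+\varepsilon}\leqslant\tau\leqslant R^{1-1/c}$. Then, as $R\to\infty$,
\[
\sum_{|p_1^c+p_2^c+p_3^c-R|\leqslant\tau}\log p_1\log p_2\log p_3\geqslant(1-o(1))\,\frac{2\,\Gamma(1+1/c)^3}{\Gamma(3/c)}\,\tau R^{3/c-1}.
\]
If the primes are required to exceed $\sigma R^{1/c}$, for a fixed $\sigma\in(0,3^{-1/c})$, then the sum is asymptotic to the volume of the corresponding real region.
\end{Corollary}

When $c<4/3$ one may take $\tau$ to be a negative power of $R$. Our next result solves Tolev's system in four primes.

\begin{Corollary}[Two inequalities in four primes]
\label{cor:two}
Let $s\geqslant4$, let $c_1>c_2>1$, let $1<\beta_1<\beta_2<s^{1-c_2/c_1}$, and let $\varepsilon>0$. If $R_1$ is sufficiently large and $\beta_1\leqslant R_2/R_1^{c_2/c_1}\leqslant\beta_2$, then there are primes $p_1,\dots,p_s$ with
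\[
|p_1^{c_r}+\dots+p_s^{c_r}-R_r|\leqslant R_r^{1-6/(5c_r)+\varepsilon}\qquad(r=1,2).
\]
\end{Corollary}

The condition on $R_2/R_1^{c_2/c_1}$ is the one imposed by Tolev. For positive reals, this ratio always lies between $1$ and $s^{1-c_2/c_1}$. Both tolerances can be made to tend to zero when $c_1<6/5$, so the corollary also improves the known ranges for five and six primes.

For longer systems we must exclude a null set of targets.

\begin{Corollary}[$m$ inequalities in $m+2$ primes]
\label{cor:many}
Let $c_1,\dots,c_m\in(1,2)$ be distinct. There is an open set $\mathcal G\subset\R^m$, containing almost every $\bb$ for which the equations $x_1^{c_r}+\dots+x_{m+2}^{c_r}=b_r$ have a common positive solution, with the following property. If $\eta<1/(2m+1)$, if $\bb$ lies in a fixed compact subset of $\mathcal G$, and if $N$ is sufficiently large, then there are primes with
\[
|p_1^{c_r}+\dots+p_{m+2}^{c_r}-b_rN^{c_r}|\leqslant N^{c_r-1-\eta}\qquad(1\leqslant r\leqslant m).
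\]
\end{Corollary}

Here the tolerances can be made to tend to zero when every $c_r$ is less than $1+1/(2m+1)$. Finally we give an example with no additive structure. It concerns rational points near a curve whose numerators and denominator are all prime.

\begin{Corollary}[Prime fractions near curves]
\label{cor:curves}
Let $\gamma_1,\dots,\gamma_m$ be positive analytic functions on an open interval $J\subset(0,\infty)$, such that $1,t,\gamma_1(t),\dots,\gamma_m(t)$ are linearly independent. Let $\eta<1/(2m+1)$ and $N^{-\eta}\leqslant\delta\leqslant1$. For large $N$ there are $\gg N^2\delta^m(\log N)^{-m-2}$ tuples of primes $(q,p_0,\dots,p_m)$ with $q\leqslant N$, $p_0/q\in J$ and
\[
|q\gamma_r(p_0/q)-p_r|\leqslant\delta\qquad(1\leqslant r\leqslant m).
\]
\end{Corollary}

\section{The main theorem}
\label{sec:main}

\subsection{Non-degeneracy}
From now on $d=m+2$. Let $U\subset(0,\infty)^d$ be open and let $F:U\to\R^m$ be smooth. Suppose that every $m$-by-$m$ minor of the derivative $DF(\bx)$ is non-zero at some point $\bx$. Then, for each ordered pair $(i,j)$ of distinct indices, $(x_i,x_j,F)$ is a system of coordinates near $\bx$. Write $\partial_i$ and $\partial_j$ for the first two partial derivatives in this system, and define the \emph{slope vector}
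\[
\ba^{ij}:=(\partial_ix_l)_{l\notin\{i,j\}}\in\R^m.
\]
Thus $\ba^{ij}$ describes the direction in which one can move along a level surface of $F$ without changing $x_j$.

\begin{Definition}[Twisted points]
\label{def:twisted}
A point $\bx\in U$ is \emph{twisted} if every $m$-by-$m$ minor of $DF(\bx)$ is non-zero and if, for all $i\neq j$,
\begin{equation}
\label{eq:wronskian}
\det(\partial_j\ba^{ij},\partial_j^2\ba^{ij},\dots,\partial_j^m\ba^{ij})\neq0\quad\text{at }\bx.
\end{equation}
\end{Definition}

The twisted points form an open set.

\begin{Example}
\label{ex:ternary}
When $m=1$, condition (\ref{eq:wronskian}) says that each coordinate, viewed on the surface as a function of the other two, has a non-zero mixed second derivative. If $F=x_1^c+x_2^c+x_3^c$ with $c>1$, then $\partial_1\partial_2x_3=(1-c)x_1^{c-1}x_2^{c-1}x_3^{1-2c}$. So every point of $(0,\infty)^3$ is twisted.
\end{Example}

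\subsection{Statement of the main theorem}

\begin{Theorem}[Main Theorem]
\label{thm:main}
Let $m\geqslant1$ and $0<\eta<1/(2m+1)$. Let $F:U\to\R^m$ be as above, and let $\cB$ be a box whose closure lies in $U$ and consists of twisted points. For $\bb\in\R^m$ and $N^{-\eta}\leqslant\delta\leqslant1$, put
\[
\cR:=\{\bx\in N\cB:\ |F(\bx/N)-\bb|\leqslant\delta/N\}.
\]
Then, uniformly in $\bb$ and $\delta$,
\begin{equation}
\label{eq:main}
\sum_{(p_1,\dots,p_d)\in\cR}\log p_1\cdots\log p_d\geqslant\vol(\cR)-o(N^2\delta^m).
\end{equation}
If $m=1$ then the sum is equal to $\vol(\cR)+o(N^2\delta)$.
\end{Theorem}

One has $\vol(\cR)\asymp N^2\delta^m$ whenever $\bb$ lies in a fixed compact subset of the open set $F(\operatorname{int}\cB)$. The exponent $1/(2m+1)$ has the correct order of magnitude in $m$. Indeed, $N\cB$ contains only $O(N^{m+2})$ integer points, so if $\delta=o(N^{-2/m})$ then $\cR\cap\Z^d$ is empty for most $\bb$. We do not obtain a matching upper bound in (\ref{eq:main}) when $m\geqslant2$, and we give no rate for the error term.

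\subsection{The proof strategy}
We cut space into cubes of side $H$, which is a little larger than $N^{m/(2m+1)}$. In each cube the surface is nearly flat. For each $j$ we look for integer vectors that are almost tangent to the surface and have $j^{th}$ coordinate zero. Adding such a vector usually takes one solution to another, without changing the $j^{th}$ variable. One expects about $H\delta^m$ of these vectors, and this is a positive power of $N$ because $\eta<1/(2m+1)$. In Sections \ref{sec:dioph} and \ref{sec:lattice} we construct them in most cubes, using the non-divergence estimate of Kleinbock and Margulis \cite{KM98}. A similar division of a manifold into generic and exceptional parts was used by Beresnevich and Yang \cite{BY23}.

Applying the Cauchy--Schwarz inequality along these vectors eliminates all the variables but one, say the $i^{th}$ (Section \ref{sec:vN}). What remains is a box norm of the primes, along generalised progressions whose density is a negative power of $N$. We cannot estimate any one of these norms.

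This is where the curvature helps. About $N/H$ cubes share the same range of $x_i$, and by (\ref{eq:wronskian}) the progressions arising from different cubes have essentially no large Fourier coefficients in common. In Section \ref{sec:concat} we deduce that the \emph{average} of the box norms is controlled by an ordinary Gowers norm, on intervals slightly longer than $N^{1/3}$. Results of this type are called concatenation theorems, and originate with Tao and Ziegler \cite{TZ16}.

The primes are Gowers uniform in almost all intervals of that length, by a theorem of Matom\"aki, Radziwi{\l}{\l}, Shao, Tao and Ter\"av\"ainen \cite{MRSTT}. Apart from a sieve majorant, this is all that the proof of Theorem \ref{thm:main} uses about the primes. We assemble the proof in Section \ref{sec:proof} and deduce the corollaries in Section \ref{sec:applications}. The appendices contain the required facts about Gowers norms and the majorant.

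\section{Diophantine approximation on curves}
\label{sec:dioph}

Let $K_0\geqslant1$, and let $J$ be a compact interval with $K_0^{-1}\leqslant|J|\leqslant K_0$. We call a smooth curve $\ba$ in $\R^m$ \emph{regular on $J$}, with constant $K_0$, if
\[
\max_{0\leqslant r\leqslant m+1}|\ba^{(r)}|\leqslant K_0\qquad\text{and}\qquad|\det(\ba',\dots,\ba^{(m)})|\geqslant K_0^{-1}
\]
throughout the $K_0^{-1}$-neighbourhood of $J$. For $K,\xi>0$ and $\theta\in\R$, put
\[
E(K,\xi,\theta):=\{t\in J:\ \|\bk\cdot\ba(t)-\theta\|\leqslant\xi\text{ for some }\bk\in\Z^m\text{ with }0<|\bk|\leqslant K\}.
\]

\begin{Proposition}
\label{prop:dioph}
Let $\gamma=1/(2m(m+1))$. If $\ba$ is regular on $J$, then
\[
\meas E(K,\xi,\theta)\ll_{m,K_0}(K^m\xi)^{\gamma}.
\]
\end{Proposition}

The case $\theta=0$ is essentially in \cite{KM98}, and the passage to general $\theta$ is a version of the transference argument of Beresnevich and Velani \cite{BV10}. We give the proof because we need uniformity in both $\ba$ and $\theta$.

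Recall that a function $P$ is \emph{$(C,a)$-good} on an interval if, for every subinterval $I$ and every $\lambda>0$,
\[
\meas\{t\in I:|P(t)|<\lambda\}\leqslant C(\lambda/\sup\nolimits_I|P|)^a|I|.
\]
Write $3^nJ$ for the interval concentric with $J$ and $3^n$ times as long.

\begin{Theorem}[{\cite[Theorem 5.2]{KM98}}]
\label{thm:KM}
Let $0<\rho_0\leqslant1/n$, and let $h:3^nJ\to\mathrm{GL}_n(\R)$ be continuous. Suppose that, for each $r\in[n]$ and each non-zero $\mathbf w\in\bigwedge^r\Z^n$, the function $|h(t)\mathbf w|$ is $(C,a)$-good on $3^nJ$ and has supremum at least $\rho_0$ on $J$. Then, for $0<\lambda\leqslant\rho_0$, the set of $t\in J$ for which $h(t)\Z^n$ has a non-zero vector of norm less than $\lambda$ has measure $O_n(C(\lambda/\rho_0)^a|J|)$.
\end{Theorem}

\begin{proof}[Proof of Proposition \ref{prop:dioph}]
We may assume that $K\geqslant1$ and that $\rho:=K^m\xi$ is sufficiently small. After cutting $J$ into $O(1)$ equal pieces, we may also assume that its length is a sufficiently small constant.

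Let $P=c_0+\mathbf c\cdot\ba$, with real coefficients satisfying $|(c_0,\mathbf c)|=1$. By regularity, one of $|P|,|P'|,\dots,|P^{(m)}|$ is $\gg1$ at the centre of $J$, and hence throughout $3^{m+1}J$. It follows that $\sup_J|P|\gg1$. It also follows, by \cite[Lemma 3.3]{KM98}, that $P$ is $(O(1),1/m)$-good on $3^{m+1}J$. (That lemma states that a function with bounded derivatives up to order $r$, whose $r^{th}$ derivative is bounded away from zero, is $(O(1),1/r)$-good.) Goodness is preserved by scaling, and by taking the maximum of several absolute values.

Suppose first that $\theta=0$. Put $\lambda=\rho^{1/(m+1)}$ and
\[
h(t)(k_0,\bk):=\big(\lambda\xi^{-1}(k_0+\bk\cdot\ba(t)),\ \lambda K^{-1}\bk\big).
\]
This is a unipotent map $u(t)$ followed by a diagonal map of determinant $1$. Let $\mathbf w\in\bigwedge^r\Z^{m+1}$ be non-zero. Each coordinate of $u(t)\mathbf w$ is an integer combination of $1,\alpha_1,\dots,\alpha_m$. Moreover, each coordinate of $\mathbf w$ occurs, up to sign, as a coefficient in one of those coordinates of $u(t)\mathbf w$ whose index set contains $0$. The diagonal map multiplies these coordinates by $(K/\lambda)^{m+1-r}\geqslant1$. So Theorem \ref{thm:KM} applies with $\rho_0\gg1$, and gives
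\begin{equation}
\label{eq:homogeneous}
\meas E(K,\xi,0)\ll\lambda^{1/m}=\rho^{2\gamma}.
\end{equation}

For general $\theta$, put $\xi'=\xi\rho^{-1/2}\leqslant\rho^{1/2}$ and $E_0=E(2K,2\xi',0)$. Then $\meas E_0\ll\rho^\gamma$ by (\ref{eq:homogeneous}). Consider the functions $P=k_0-\theta+\bk\cdot\ba$ with $k_0\in\Z$, $\bk\in\Z^m$ and $0<|\bk|\leqslant K$. For each of them, consider the connected components $I$ of $\{t\in J:|P(t)|<\xi'\}$. Since $\sup_J|P|\gg1$ we have $\sup_I|P|=\xi'$, and so
\begin{equation}
\label{eq:component}
\meas\{t\in I:|P(t)|\leqslant\xi\}\ll\rho^{1/(2m)}|I|.
\end{equation}
The sets on the left of (\ref{eq:component}) cover $E(K,\xi,\theta)$.

On subtracting two of the functions $P$, one sees that the sets $I\setminus E_0$ are pairwise disjoint. Hence the intervals with $\meas(I\cap E_0)\leqslant|I|/2$ have total length at most $2|J|$, and by (\ref{eq:component}) they contribute $O(\rho^{1/(2m)})$. The union of the remaining intervals has measure at most $4\meas E_0$, because any finite family of intervals has a subfamily with the same union which covers no point more than twice. The proposition follows.
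\end{proof}

\section{Lattice points near the surface}
\label{sec:lattice}

From here until the end of Section \ref{sec:proof} we assume the hypotheses of Theorem \ref{thm:main}. Define $\kappa\in(0,1/15)$ by $\eta=\frac1{2m+1}-(m+4)\kappa$, and put
\begin{gather*}
\varepsilon=\frac{\kappa}{8m+20},\qquad Q=N^{\frac1{2m+1}-\kappa},\qquad L=\lfloor N^{(m+1)\kappa}\rfloor,\\
H=NQ^{-m-1}=N^{\frac m{2m+1}+(m+1)\kappa},\qquad A=Q^mL,\qquad M=\lfloor N^{1/3+\kappa/2}\rfloor.
\end{gather*}
Then $H\leqslant N^{2/3}$, and
\begin{equation}
\label{eq:parameters}
N^{1/3+\kappa}\ll A\leqslant HN^{-\kappa},\qquad L/Q\leqslant\delta N^{-2\kappa}.
\end{equation}
Let $w=w(N)$ tend to infinity sufficiently slowly, and put $W=\prod_{p\leqslant w}p$. In particular we assume that $W\leqslant\log N$.

By cutting $\cB$ into $O(1)$ smaller boxes, we may assume the following for each pair $i\neq j$. The map $\bx\mapsto(x_i,x_j,F(\bx))$ is a diffeomorphism from an open set of twisted points containing $\overline{\cB}$ onto a neighbourhood of a compact box $J_i\times J_j\times J_F$, and the interior of this box contains the image of $\overline{\cB}$. We may also assume that $\cR$ is non-empty, so that $\bb\in J_F$ for large $N$. In these coordinates the curves $t\mapsto\ba^{ij}(u,t,\bb)$, for $u\in J_i$, are regular on $J_j$ with constant $O(1)$.

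\subsection{Cubes and columns}
Partition $\R$ into the intervals $(nH,(n+1)H]$, and partition $\R^d$ into the corresponding cubes $\cC=I_1(\cC)\times\dots\times I_d(\cC)$. We only consider those cubes for which $\cR_\cC:=\cR\cap\cC$ is non-empty. For each of them we fix a point $\bx_\cC$ with $N\bx_\cC\in\cR_\cC$. An \emph{$i$-column} is the set of all such cubes with a given value of $I_i(\cC)$.

Any two of the intervals $I_l(\cC)$ determine $\cC$ up to $O(1)$ choices. Hence there are $O(N/H)$ non-empty $i$-columns, each containing $O(N/H)$ cubes. We put
\[
\Delta:=H^2\delta^m,
\]
so that $\vol(\cR_\cC)\ll\Delta$ and $(N/H)^2\Delta=N^2\delta^m$.

\begin{Lemma}
\label{lem:column}
Let $i\neq j$, let $\theta\in\R$, and let $0<\rho\leqslant1$. In any $i$-column, there are $O(\rho^\gamma N/H)$ cubes for which some $\bk\in\Z^m$ satisfies
\[
0<|\bk|\ll\rho Q\qquad\text{and}\qquad\|\bk\cdot\ba^{ij}(\bx_\cC)-\theta\|\ll\rho Q^{-m}.
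\]
\end{Lemma}
\begin{proof}
Choose $u$ such that $Nu$ lies in the interval defining the column, and put $\ba(t)=\ba^{ij}(u,t,\bb)$. If $Nt\in I_j(\cC)$ then $|\ba(t)-\ba^{ij}(\bx_\cC)|\ll H/N=Q^{-m-1}$. So, for each cube being counted, the interval $N^{-1}I_j(\cC)$ lies in $E(O(\rho Q),O(\rho Q^{-m}),\theta)$. These intervals have length $H/N$ and bounded overlap. Now apply Proposition \ref{prop:dioph}.
\end{proof}

\subsection{Good cubes}
Give $\R^d$ the norm
\[
\|\bv\|_\cC:=\max\big(Q^{-m}|\bv|,\ Q|DF(\bx_\cC)\bv|\big).
\]
Let $V_j=\{\bv\in\R^d:v_j=0\}$. For $i\neq j$, write $\bv^{ij}=(v_l)_{l\notin\{i,j\}}$ and $\ba=\ba^{ij}(\bx_\cC)$. If $\bv\in V_j$, then $DF(\bx_\cC)\bv$ is the image of $\bv^{ij}-v_i\ba$ under an $m$-by-$m$ submatrix of $DF(\bx_\cC)$. Therefore, on $V_j$, the norm $\|\bv\|_\cC$ is comparable to the supremum norm of
\begin{equation}
\label{eq:coordinates}
\big(Q^{-m}v_i,\ Q(\bv^{ij}-v_i\ba)\big).
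\end{equation}
The change of coordinates (\ref{eq:coordinates}) has determinant $1$. The dual norm of the functional $\bv\mapsto k_0v_i+\bk\cdot\bv^{ij}$ on $V_j$ is comparable to
\begin{equation}
\label{eq:dual}
\max\big(Q^m|k_0+\bk\cdot\ba|,\ Q^{-1}|\bk|\big).
\end{equation}

\begin{Definition}[Good cubes]
A cube $\cC$ is \emph{good} if, for every $j\in[d]$, the lattice $\Z^d\cap V_j$ has a basis $\bg_{j,0},\dots,\bg_{j,m}$ with $\|\bg_{j,r}\|_\cC\leqslant N^\varepsilon$ for all $r$. Otherwise it is \emph{bad}.
\end{Definition}

\begin{Lemma}
\label{lem:bad}
The number of bad cubes is $\ll N^{-\Omega(1)}(N/H)^2$.
\end{Lemma}
\begin{proof}
Suppose that the condition fails for $j$, and choose any $i\neq j$. A lattice has a basis whose norms are at most a constant times its last successive minimum. The product of that minimum and the first minimum of the dual lattice is $O(1)$. (For these facts see \cite[Chapters V and VIII]{Ca59}.) So some non-zero $(k_0,\bk)\in\Z^{m+1}$ makes (\ref{eq:dual}) of size $O(N^{-\varepsilon})$. This forces $\bk\neq\mathbf 0$, and we apply Lemma \ref{lem:column} with $\theta=0$ and $\rho=N^{-\varepsilon}$.
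\end{proof}

For each good cube we fix such bases, and we define the random vectors
\begin{equation}
\label{eq:moves}
\bv_j:=\sum_{r=0}^mu_{j,r}\bg_{j,r}\in\Z^d\cap V_j\qquad(j\in[d]),
\end{equation}
where the $u_{j,r}$ are independent and uniformly distributed on $[L]$. For $i\neq j$, let $\mu^{ij}_\cC$ be the law of the $i^{th}$ coordinate of $\bv_j$. It is supported on integers of size $O(AN^\varepsilon)$. The next lemma is where the variation of the tangent plane along a column is used.

\begin{Lemma}[No common frequencies]
\label{lem:fourier}
Let $i\neq j$, and suppose that $\|\theta\|\geqslant N^{(m+2)\varepsilon}/A$. Then, summing over the good cubes in any $i$-column,
\[
\sum_{\cC}|\widehat{\mu^{ij}_\cC}(\theta)|\ll N^{-\Omega(1)}N/H.
\]
\end{Lemma}
\begin{proof}
It is enough to count the cubes with $|\widehat{\mu^{ij}_\cC}(\theta)|\geqslant N^{-\varepsilon}$. Let $a_r$ be the $i^{th}$ coordinate of $\bg_{j,r}$. Summing geometric series gives $\|\theta a_r\|\leqslant N^\varepsilon/L$ for every $r$.

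Since the $\bg_{j,r}$ form a lattice basis, there is a functional $k_0v_i+\bk\cdot\bv^{ij}$, with integer coefficients, whose value at each $\bg_{j,r}$ is the nearest integer to $\theta a_r$. The functional with coefficients $(k_0-\theta,\bk)$ is then at most $N^\varepsilon/L$ in size on each basis vector. In the coordinates (\ref{eq:coordinates}), the matrix of the basis has determinant $\pm1$ and entries $O(N^\varepsilon)$. Its inverse therefore has entries $O(N^{m\varepsilon})$. Putting $\rho=N^{(m+1)\varepsilon}/L$, we conclude from (\ref{eq:dual}) that
\[
|\bk|\ll\rho Q,\qquad|k_0-\theta+\bk\cdot\ba^{ij}(\bx_\cC)|\ll\rho Q^{-m}=N^{(m+1)\varepsilon}/A.
\]
The hypothesis on $\theta$ forces $\bk\neq\mathbf 0$. As $\rho\ll N^{-\Omega(1)}$, Lemma \ref{lem:column} completes the proof.
\end{proof}

\subsection{Counting in a good cube}
Call $\bv\in\R^d$ \emph{short} if $\|\bv\|_\cC\leqslant LN^{2\varepsilon}$. If $\bv$ is short and $\bx$ is within $O(H)$ of $\cC$, then (\ref{eq:parameters}) gives
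\begin{equation}
\label{eq:short}
\begin{gathered}
|\bv|\leqslant HN^{-\kappa/2},\\
N\Big|F\Big(\frac{\bx+\bv}N\Big)-F\Big(\frac\bx N\Big)\Big|\ll|DF(\bx_\cC)\bv|+\frac HN|\bv|\ll\frac{LN^{2\varepsilon}}Q\leqslant\delta N^{-\kappa}.
\end{gathered}
\end{equation}

\begin{Lemma}
\label{lem:count}
Let $\cC$ be good, let $\mathbf a\in\Z^d$, and put $S=\cR_\cC\cap(\mathbf a+W\Z^d)$.
\begin{enumerate}[(1)]
\item If $\bv$ is short, then the symmetric difference of $\cR_\cC$ and $\cR_\cC+\bv$ contains $O(\Delta N^{-\kappa/2})$ integer points.
\item $W^d|S|=\vol(\cR_\cC)+O(\Delta N^{-\kappa/2})$.
\item The number of points of $S$ with a given $i^{th}$ coordinate is $O(W^{1-d}H\delta^m)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\mathcal E$ be the set of points whose distances from $\cR_\cC$ and from its complement, in the norm $\|\cdot\|_\cC$, are both at most $2LN^{2\varepsilon}$. By (\ref{eq:short}), a point $\bx\in\mathcal E$ lies within $O(H)$ of $\cC$ and satisfies $N|F(\bx/N)-\bb|\ll\delta$. In addition, either some $x_i$ is within $O(HN^{-\kappa/2})$ of an endpoint of the $i^{th}$ side of $\cC\cap N\cB$, or some $N(F_r(\bx/N)-b_r)$ is within $O(\delta N^{-\kappa})$ of $\pm\delta$. Each coordinate system $(x_i,x_j,NF(\bx/N))$ has Jacobian $\asymp1$, and so $\vol(\mathcal E)\ll\Delta N^{-\kappa/2}$.

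Choose $d$ linearly independent vectors among the $\bg_{j,r}$. The parallelepiped that they span contains a measurable fundamental domain $\mathcal F$ for $\Z^d$, and all the elements of $\mathcal F$ and of $W\mathcal F$ are short. The translates of $\mathcal F$ by the points counted in part (1) are disjoint subsets of $\mathcal E$, which proves that part. The symmetric difference of $S+W\mathcal F$ and $\cR_\cC$ also lies in $\mathcal E$, which proves part (2).

For part (3), translate the half-open parallelepiped spanned by $W\bg_{i,0},\dots,W\bg_{i,m}$ by each of the points being counted. The translates are disjoint, they lie in one translate of $V_i$, and each has $(d-1)$-dimensional volume $W^{d-1}$. By (\ref{eq:short}), their union has $(d-1)$-dimensional volume $O(H\delta^m)$.
\end{proof}

\section{A Generalised von Neumann Theorem}
\label{sec:vN}

The letter $a$ will denote an element of $[W]$ that is coprime to $W$. Define
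\[
\lambda_a(y):=\frac{\varphi(W)}W\Lambda'(Wy+a)
\]
if $N^{1/2}\leqslant Wy+a\leqslant N^2$, and $\lambda_a(y):=0$ otherwise.

All random variables below take finitely many values. A random vector $\xi\in\Z^n$ is \emph{well distributed} if, for every $q\geqslant1$, its reduction modulo $q$ is within total variation distance $O(qN^{-\kappa})$ of the uniform distribution on $(\Z/q\Z)^n$. The property is preserved by deleting coordinates, by adding an independent vector, and by forming a tuple of $O(1)$ independent well distributed vectors. The vector $\bv_j$ in (\ref{eq:moves}) is well distributed as an element of $\Z^{[d]\setminus\{j\}}$, because the $\bg_{j,r}$ form a basis of that lattice. For a set $S$ of coordinates we write $\xi(S)=\sum_{l\in S}\xi_l$.

\begin{Proposition}[The majorant]
\label{prop:majorant}
Fix $t_0\geqslant1$. There are functions $\nu_a:\Z\to[1/2,\infty)$, with $\lambda_a\ll\nu_a$ and with $\nu_a(y)\ll N^{o(1)}$ for $|y|\ll N$, that have the following property. If $\xi$ is well distributed, if $t\leqslant t_0$, and if $S_1,\dots,S_t$ are distinct non-empty sets of coordinates, then
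\[
\E\prod_{l=1}^t\nu_{a_l}(y_l+\xi(S_l))=1+o(1),
\]
uniformly in the residues $a_l$ and the integers $y_l$.
\end{Proposition}

This is the usual linear forms estimate, and its proof is recalled in Appendix \ref{app:sieve}. The number of factors in each of our applications will be bounded in terms of $m$ and $\eta$ alone, and we fix $t_0$ accordingly.

The next lemma is a form of the weighted generalised von Neumann inequality of Green and Tao \cite[Appendix B]{GT10}. Let $s\geqslant1$. Let $Y,X_1,\dots,X_s,Z$ be independent well distributed random vectors, where $Y$ may be absent, and let $\xi$ be the tuple that they form. A \emph{factor} is a random variable $\phi(y+\xi(S))$, where $y\in\Z$, the set $S$ is non-empty, and $\phi:\Z\to\R$ satisfies $|\phi|\ll\nu_a$ for some $a$. We call $S$ its \emph{support} and $\nu_a(y+\xi(S))$ its \emph{majorant}. A factor is
\begin{itemize}
\item \emph{principal} if its support meets every $X_r$ and does not meet $Z$;
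\item \emph{auxiliary} if its support meets $Z$ and misses some $X_r$.
\end{itemize}
We write $X_r^{(0)},X_r^{(1)}$ for independent copies of $X_r$.

\begin{Lemma}
\label{lem:vN}
Suppose that we are given $O(1)$ factors with distinct supports, each of which is principal or auxiliary. Let $P^+$ be the product of the majorants of the principal factors, and let $B$ be the product of the auxiliary factors. Then, for any real function $P=P(Y,X_1,\dots,X_s)$ with $|P|\ll P^+$,
\[
|\E\,PB|^{2^s}\ll\E\prod_{\sigma\in\{0,1\}^s}P(Y,X_1^{(\sigma_1)},\dots,X_s^{(\sigma_s)})+o(1).
\]
\end{Lemma}
\begin{proof}
After scaling, we may assume that $|P|\leqslant P^+$ and that each factor is bounded by its majorant. For an auxiliary factor $\phi$, let $\dep(\phi)$ be the set of $r$ for which its support meets $X_r$. For $J\subseteq[s]$, let $\phi_J$ denote $\phi$ if $J\subseteq\dep(\phi)$, and its majorant otherwise. Put
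\[
T_J:=\E\prod_{\sigma\in\{0,1\}^J}P^{(\sigma)}\prod_{\phi\text{ auxiliary}}\ \prod_{\sigma\in\{0,1\}^{J\cap\dep(\phi)}}\phi_J^{(\sigma)},
\]
where the superscript indicates that $X_r$ is replaced by $X_r^{(\sigma_r)}$ for each $r$ indexing $\sigma$. The support of a copy of a factor determines both the factor and $\sigma$. So all the supports remain distinct, and Proposition \ref{prop:majorant} applies to any product of the corresponding majorants.

Let $r\notin J$. Write the integrand of $T_J$ as $B_1B_2$, where $B_1$ collects the copies of those $\phi$ with $r\notin\dep(\phi)$. Let $B_1^+$ be the product of their majorants. By the Cauchy--Schwarz inequality,
\[
T_J^2\leqslant\E B_1^+\cdot\E\big[B_1^+(\E_{X_r}B_2)^2\big]=(1+o(1))T_{J\cup\{r\}}.
\]
Therefore $|\E\,PB|^{2^s}=|T_\emptyset|^{2^s}\ll T_{[s]}$.

Now $T_{[s]}=\E\,\Pi V$, where $\Pi=\prod_\sigma P^{(\sigma)}$ and $V$ is a product of majorants whose supports all meet $Z$. Put $\Pi^+=\prod_\sigma(P^+)^{(\sigma)}$ and $\overline V=\E_ZV$. Proposition \ref{prop:majorant} gives $\E\,\Pi^+\overline V^{\,n}=1+o(1)$ for $n=0,1,2$. For $n=2$ one uses two copies of $Z$, and the supports are distinct because those in $V$ meet $Z$. Since $\Pi$ does not depend on $Z$,
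\[
|T_{[s]}-\E\,\Pi|^2\leqslant\E\,\Pi^+\cdot\E\,\Pi^+(\overline V-1)^2=o(1).\qedhere
\]
\end{proof}

For $f:\Z\to\R$, $y\in\Z$ and probability measures $\mu_1,\dots,\mu_s$ on $\Z$, define
\[
\Box_y(f;\mu_1,\dots,\mu_s):=\E\prod_{\sigma\in\{0,1\}^s}f(y+h^{(\sigma)}),\qquad h^{(\sigma)}:=\sum_{r=1}^sh_r^{(\sigma_r)}.
\]
Here $h_r^{(0)}$ and $h_r^{(1)}$ have law $\mu_r$, and all $2s$ variables are independent. This quantity is non-negative and symmetric in the measures. It is $O(1)$ if $|f|\ll\nu_a$ and the measures are well distributed.

\begin{Corollary}
\label{cor:vN}
Let $\cC$ be a good cube, and let $\bv=\bv_1+\dots+\bv_d$. Let $\by\in\Z^d$, and let $f_1,\dots,f_d:\Z\to\R$ satisfy $|f_l|\ll\nu_{a_l}$. Then, for each $i$,
\[
\Big|\E\prod_{l=1}^df_l(y_l+v_l)\Big|^{2^{d-1}}\ll\Box_{y_i}\big(f_i;(\mu_\cC^{ij})_{j\neq i}\big)+o(1).
\]
\end{Corollary}
\begin{proof}
Apply Lemma \ref{lem:vN} with $Z=\bv_i$, and with the vectors $\bv_j$, $j\neq i$, as the $X_r$. The support of the $l^{th}$ factor consists of the $l^{th}$ coordinates of the $\bv_j$ with $j\neq l$. So the $i^{th}$ factor is principal, and the others are auxiliary.
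\end{proof}

\section{Concatenation}
\label{sec:concat}

Let $\upsilon$ be the uniform measure on $[M]$. We abbreviate $\Box_y(f;\upsilon,\dots,\upsilon)$, with $k$ copies of $\upsilon$, to $\Box^k_y(f)$.

\begin{Proposition}[Concatenation under a majorant]
\label{prop:concat}
Fix $s\geqslant2$ and $\beta>0$. Let $\omega$ be uniformly distributed on a finite set. For each $\omega$, let $\mu_1^\omega,\dots,\mu_s^\omega$ be well distributed measures supported on integers of size $O(AN^\varepsilon)$. Suppose that
\begin{equation}
\label{eq:decay}
\E_\omega|\widehat{\mu_j^\omega}(\theta)|\ll N^{-\beta}\qquad\text{for all }j\in[s]\text{ and }\|\theta\|\geqslant N^{(m+2)\varepsilon}/A.
\end{equation}
Let $I$ be an interval of $\asymp H/W$ integers of size $O(N)$, and let $f:\Z\to\R$ satisfy $|f|\ll\nu_a$. Then
\[
\big(\E_\omega\E_{y\in I}\Box_y(f;\mu_1^\omega,\dots,\mu_s^\omega)\big)^C\ll\E_{y\in I}\Box_y^k(f)+o(1),
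\]
where $C\geqslant1$ and $k\geqslant3$ depend only on $s$ and $\beta$.
\end{Proposition}

The Cauchy--Schwarz scheme in the proof follows that of Kuca \cite{Ku23} and of Kravitz, Kuca and Leng \cite{KKL24} for bounded functions. Lemma \ref{lem:vN} lets us carry the majorant through it. We will repeatedly shift $y$ by $O(AN^\varepsilon)$ inside an average over $I$. By (\ref{eq:parameters}) this costs only $o(1)$, since all our integrands are $O(N^{o(1)})$.

Let $\omega_1,\omega_2,\dots$ be independent copies of $\omega$, and call the subscripts \emph{labels}. A \emph{word} of length $n$ is a random measure of the form
\[
\mu_{j_1}^{\omega_{t_1}}*\dots*\mu_{j_n}^{\omega_{t_n}},
\]
in which the labels $t_1,\dots,t_n$ are distinct. For a list $\cD$ of words, put $\cN(\cD):=\E\,\E_{y\in I}\Box_y(f;\cD)$, where the outer expectation is over all the $\omega_t$.

\begin{Lemma}[Doubling a word]
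\label{lem:double}
Let $T$ be a set of labels, and let $\cD=(D_0,\dots,D_n,E_1,\dots,E_t)$ be a list of $O(1)$ words of length $O(1)$. Suppose that $D_0$ uses only labels from $T$, and that $E_1,\dots,E_t$ use none. Assign a new label to each element of $T$, and let $\widetilde D_r$ be the result of substituting these new labels into $D_r$. Then
\[
\cN(\cD)^{2^{2n+1}}\ll\cN(D_0*\widetilde D_0,\ D_1,\dots,D_n,\ \widetilde D_1,\dots,\widetilde D_n,\ E_1,\dots,E_t)+o(1).
\]
\end{Lemma}
\begin{proof}
Let $h$, $\tilde h$ and $z$ denote the random variables attached to the $D_r$, the $\widetilde D_r$ and the $E_r$ respectively. Put $G(y)=\prod_{\tau\in\{0,1\}^t}f(y+z^{(\tau)})$, and define $G^+$ in the same way with $\nu_a$ in place of $f$. In what follows, $\sigma=(\sigma_0,\dots,\sigma_n)$ ranges over $\{0,1\}^{n+1}$. Shifting $y$ by $-h^{(\mathbf 0)}$ gives
\[
\cN(\cD)=\E\Big[G(y)\ \E'\prod_{\sigma\neq\mathbf 0}G(y+h^{(\sigma)}-h^{(\mathbf 0)})\Big]+o(1),
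\]
where $\E'$ averages over $h$ and over the $\omega_l$ with $l\in T$. The variable $y$ is well distributed, so $\E\,G^+(y)=1+o(1)$. We apply the Cauchy--Schwarz inequality with the weight $G^+(y)$, expand the square, and shift $y$ by $h^{(\mathbf 0)}+\tilde h^{(\mathbf 0)}$. This gives
\begin{equation}
\label{eq:afterCS}
\cN(\cD)^2\ll\E\,G^+(y+h^{(\mathbf 0)}+\tilde h^{(\mathbf 0)})\,\Pi+o(1),
\end{equation}
where
\[
\Pi:=\prod_{\sigma\neq\mathbf 0}G(y+h^{(\sigma)}+\tilde h^{(\mathbf 0)})\,G(y+h^{(\mathbf 0)}+\tilde h^{(\sigma)}).
\]
Now fix all the $\omega_l$. The remaining variables are independent and well distributed, and the factors in (\ref{eq:afterCS}) have distinct supports. We apply Lemma \ref{lem:vN} twice.

The first application removes the weight. Take the $h_r^{(0)}$ and $\tilde h_r^{(0)}$ with $0\leqslant r\leqslant n$ as the $X$ variables. Let $Z$ consist of all the $h_r^{(1)}$ and $\tilde h_r^{(1)}$, and let $Y=(y,z)$. The factors of $G^+$ are principal, and those of $\Pi$ are auxiliary. Since $\nu_a\geqslant1/2$, we may take $P=G^+-1$. The resulting average of a product of copies of $G^+-1$ is $o(1)$, as one sees by expanding it and using Proposition \ref{prop:majorant}. Hence $\E\,G^+\Pi=\E\,\Pi+o(1)$.

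For the second application, take the $h_r^{(0)}$ and $\tilde h_r^{(0)}$ with $1\leqslant r\leqslant n$ as the $X$ variables. Let $Z$ consist of the $h_r^{(1)}$ and $\tilde h_r^{(1)}$ with $1\leqslant r\leqslant n$, and put all the other variables in $Y$. The factors of $\Pi$ with $\sigma=(1,0,\dots,0)$ are principal, and the rest are auxiliary. Writing $x=y+\sum_{r=1}^n(h_r^{(0)}+\tilde h_r^{(0)})$, the product of the principal factors is
\[
P=G(x+h_0^{(1)}+\tilde h_0^{(0)})\,G(x+h_0^{(0)}+\tilde h_0^{(1)}).
\]
The two shifts of $x$ here are independent, and each has law $D_0*\widetilde D_0$. So Lemma \ref{lem:vN} gives $|\E\,\Pi|^{2^{2n}}\ll\E_{y\in I}\Box_y(f;\cD')+o(1)$, where $\cD'$ is the list on the right-hand side of the lemma. (If $n=0$ then $\Pi=P$, and this bound is immediate.) Averaging over the $\omega_l$ and using H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:concat}]
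We first make all the words long. Suppose that every word in a list has length at least $\ell$, and call a word \emph{deficient} if its length is less than $2\ell$. We maintain a partition of the labels in use into blocks, such that each deficient word has all its labels in one block. Initially there is a single block.

If a block $T$ contains $b\geqslant1$ deficient words, apply Lemma \ref{lem:double}. Take $D_0$ to be one of these words, and take $D_1,\dots,D_n$ to be all the other words that use a label from $T$. Let the new labels form a new block. Then $T$ and the new block each contain $b-1$ deficient words, and the counts for the other blocks are unchanged. So the sum of $3^b$ over all the blocks decreases, and after boundedly many steps no word is deficient.

We start from the list $\cD_0=(\mu_1^{\omega_1},\dots,\mu_s^{\omega_1})$, and carry out this procedure at least once and as often as necessary. We arrive at a list $\cD$ of $k\geqslant3$ words, each of length at least $2/\beta$, such that $\cN(\cD_0)^C\ll\cN(\cD)+o(1)$. The numbers $k$ and $C$, and the lengths of the words, depend only on $s$ and $\beta$.

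Next we smooth the words. Let $D$ be a word of $\cD$, and put $\theta_1=N^{(m+2)\varepsilon}/A$. Since the labels of $D$ are distinct, (\ref{eq:decay}) gives $\E|\widehat D(\theta)|\ll N^{-2}$ for $\|\theta\|\geqslant\theta_1$. Both $D$ and $D*\upsilon$ are supported on $O(AN^\varepsilon)$ integers, and $|1-\widehat\upsilon(\theta)|\ll\min(1,M\|\theta\|)$. By Fourier inversion,
\[
\E\|D-D*\upsilon\|_{\ell^1}\ll AN^\varepsilon(M\theta_1^2+N^{-2})\ll N^{(2m+5)\varepsilon}\frac MA+N^{-1}\ll N^{-\kappa/4}.
\]
So we may replace every $D$ by $D*\upsilon$ in $\cN(\cD)$, at a cost of $o(1)$.

Finally, condition on the variables $h$ attached to the words of $\cD$. The Gowers--Cauchy--Schwarz inequality (\ref{eq:GCS}) bounds the remaining average by
\[
\prod_{\sigma\in\{0,1\}^k}\Box^k_{y+h^{(\sigma)}}(f)^{1/2^k}\leqslant2^{-k}\sum_{\sigma\in\{0,1\}^k}\Box^k_{y+h^{(\sigma)}}(f).
\]
Averaging over $y\in I$ and shifting $y$, we get $\cN(\cD)\leqslant\E_{y\in I}\Box^k_y(f)+o(1)$.
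\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

For the sake of Corollary \ref{cor:equation}, we include a weight
\[
\psi(x):=\Psi(|x|^c),
\]
where $c\in(1,4/3)$ and the smooth function $\Psi:\R/\Z\to[0,1]$ are fixed. For Theorem \ref{thm:main} itself one takes $\Psi\equiv1$. Put
\[
f_a(y):=(\lambda_a(y)-1)\psi(Wy+a),\qquad\Lambda_W(n):=\frac W{\varphi(W)}1_{(n,W)=1}.
\]
The following is deduced from \cite{MRSTT} in Appendix \ref{app:gowers}.

\begin{Proposition}
\label{prop:uniform}
Fix $k\geqslant3$ and $0<C_1<C_2$. The average of $\Box^k_y(f_a)$ over the integers $y\in[C_1N/W,C_2N/W]$ is $o(1)$, uniformly in $a$.
\end{Proposition}

We can now compare the primes with $\Lambda_W$ in the good cubes.

\begin{Proposition}
\label{prop:compare}
Let $G(\bn):=\psi^\otimes(\bn)\big((\Lambda')^\otimes(\bn)-\Lambda_W^\otimes(\bn)\big)$. Then
\[
\sum_{\cC\text{ good}}\Big|\sum_{\bn\in\cR_\cC\cap\Z^d}G(\bn)\Big|=o(N^2\delta^m).
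\]
\end{Proposition}
\begin{proof}
Let $\cC$ be good, and let $\bv=\bv_1+\dots+\bv_d$. The vector $W\bv$ is always short, and $G\ll(\log N)^d$ in the relevant range. So Lemma \ref{lem:count}(1) gives
\[
\sum_{\bn\in\cR_\cC\cap\Z^d}G(\bn)=\sum_{\bn\in\cR_\cC\cap\Z^d}\E\,G(\bn+W\bv)+o(\Delta).
\]
The summand on the right vanishes unless $\bn=W\by+\mathbf a$ with every $a_l\in[W]$ coprime to $W$. In that case, telescoping shows that $G(\bn+W\bv)$ is $(W/\varphi(W))^d$ times
\[
\sum_{i=1}^df_{a_i}(y_i+v_i)\prod_{l<i}\lambda_{a_l}(y_l+v_l)\prod_{l\neq i}\psi(W(y_l+v_l)+a_l).
\]
Corollary \ref{cor:vN} applies to each of these $d$ terms, and bounds the $i^{th}$ by a quantity that depends only on $\cC$, $a_i$ and $y_i$. For an interval $I$, write $I^{(a)}=\{y\in\Z:Wy+a\in I\}$. Summing over $\bn$ with the help of Lemma \ref{lem:count}(3), and using H\"older's inequality, we obtain
\begin{equation}
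\label{eq:onecube}
\sum_{\bn\in\cR_\cC\cap\Z^d}G(\bn)\ll\Delta\sum_{i=1}^d\E_a\Big(\E_{y\in I_i(\cC)^{(a)}}\Box_y\big(f_a;(\mu^{ij}_\cC)_{j\neq i}\big)\Big)^{1/2^{d-1}}+o(\Delta).
\end{equation}

Fix $i$ and $a$, and sum the corresponding term of (\ref{eq:onecube}) over the good cubes in the $i$-column defined by an interval $I$. If there are fewer than $N/(H\log N)$ such cubes then the sum is $o(\Delta N/H)$, as each box average is $O(1)$. Otherwise, let $\omega$ be a uniformly random good cube in the column. By Lemma \ref{lem:fourier}, hypothesis (\ref{eq:decay}) holds with some $\beta>0$ depending only on $m$ and $\eta$. Proposition \ref{prop:concat} and H\"older's inequality show that the sum is
\[
\ll\frac{\Delta N}H\Big(\big(\E_{y\in I^{(a)}}\Box^k_y(f_a)\big)^{1/(2^{d-1}C)}+o(1)\Big).
\]
There are $O(N/H)$ columns. The corresponding intervals $I^{(a)}$ are disjoint, and they lie in an interval of the form $[C_1N/W,C_2N/W]$. By H\"older's inequality and Proposition \ref{prop:uniform}, the total is $o(\Delta N^2/H^2)=o(N^2\delta^m)$.
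\end{proof}

When $m=1$ the bad cubes are negligible as well.

\begin{Lemma}
\label{lem:badpoints}
If $m=1$, then the number of integer points of $\cR$ that lie in bad cubes is $\ll N^{2-\Omega(1)}\delta$.
\end{Lemma}
\begin{proof}
Here $H=N^{1/3+2\kappa}$ and $\delta\geqslant N^{-1/3+5\kappa}$, so $H^2/N\leqslant\delta$. Write $\alpha_\cC=\ba^{12}(\bx_\cC)\in\R$. If $\bn,\bn'\in\cR_\cC$, then $|DF(\bx_\cC)(\bn-\bn')|\ll\delta+H^2/N\ll\delta$. If also $n_2=n_2'$, this says that $|(n_3-n_3')-\alpha_\cC(n_1-n_1')|\ll\delta$. Using the Fej\'er kernel, we deduce that
\[
|\cR_\cC\cap\Z^3|\ll H\cdot\#\{|h|\leqslant H:\|h\alpha_\cC\|\ll\delta\}\ll H\delta\sum_{0\leqslant k\leqslant1/\delta}\min(H,\|k\alpha_\cC\|^{-1}).
\]
By Lemma \ref{lem:bad}, the terms with $k=0$ contribute $O(N^{2-\Omega(1)}\delta)$ in total.

We sum the other terms over all cubes, good or bad. In a $1$-column the numbers $\alpha_\cC$ are bounded, and by (\ref{eq:wronskian}) any interval of length $H/N$ contains $O(1)$ of them. Since $kH/N\leqslant1$, the sum of $\min(H,\|k\alpha_\cC\|^{-1})$ over a column is $\ll kH+(N/H)\log N$. Summing over $1\leqslant k\leqslant1/\delta$ gives
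\[
\ll H\delta^{-2}+\frac{N\log N}{H\delta}\ll N^{1-\kappa}.
\]
Multiplying by $H\delta$, and by the number of columns, gives $O(N^{2-\kappa}\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:count}(2), the sum of $\Lambda_W^\otimes$ over the integer points of $\cR_\cC$ is $\vol(\cR_\cC)+o(\Delta)$ for every good cube. By Lemma \ref{lem:bad}, the part of $\cR$ in bad cubes has volume $o(N^2\delta^m)$. So Proposition \ref{prop:compare}, with $\Psi\equiv1$, shows that the good cubes contribute $\vol(\cR)+o(N^2\delta^m)$ to the left-hand side of (\ref{eq:main}). The contribution of the bad cubes is non-negative. When $m=1$ it is $o(N^2\delta)$, by Lemma \ref{lem:badpoints}.
\end{proof}

For use below, we note that Proposition \ref{prop:compare} and Lemma \ref{lem:badpoints} also give
\begin{equation}
\label{eq:weighted}
\sum_{\bn\in\cR\cap\Z^3}(\psi\Lambda')^\otimes(\bn)=\sum_{\bn\in\cR\cap\Z^3}(\psi\Lambda_W)^\otimes(\bn)+o(N^2\delta)\qquad\text{when }m=1.
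\end{equation}

\section{Deduction of the corollaries}
\label{sec:applications}

\subsection{Three primes}
In this subsection $F=x_1^c+x_2^c+x_3^c$, for which every point is twisted (Example \ref{ex:ternary}).

\begin{proof}[Proof of Corollary \ref{cor:ternary}]
Apply Theorem \ref{thm:main} with $N=R^{1/c}$, $\cB=(\sigma,2]^3$, $b=1$ and $\delta=\tau N^{1-c}$. The hypothesis on $\tau$ says that $N^{-1/3+c\varepsilon}\leqslant\delta\leqslant1$, and so the second assertion follows. The volume in question is $(2J_\sigma+o(1))\tau R^{3/c-1}$, where $J_\sigma$ is the density at $1$ of the image under $F$ of Lebesgue measure on $\cB$. As $\sigma\to0$, this density increases to Dirichlet's integral $\Gamma(1+1/c)^3/\Gamma(3/c)$. This gives the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equation}]
Take $N=r^{1/c}$, $\cB=(1/4,1]^3$, $b=1+3/(2r)$ and $\delta=N^{1-c}/2$. This choice of $\delta$ is permitted because $c<4/3$. The region $\cR$ is then defined by $r+1\leqslant\sum_lx_l^c\leqslant r+2$. Let $\Psi$ be supported in $(2/5,3/5)$ and not identically zero. If $\bx\in N\cB$ and $\psi^\otimes(\bx)\neq0$, then $\bx\in\cR$ if and only if $\sum_l\lfloor x_l^c\rfloor=r$. So it is enough to prove that the sum on the right of (\ref{eq:weighted}) is $\gg N^{3-c}$.

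That sum equals $\int_0^1T(\theta)^3e(-r\theta)\,d\theta$, where we put
\[
T(\theta):=\sum_{N/4<n\leqslant N}\Lambda_W(n)\psi(n)e(\theta\lfloor n^c\rfloor),\qquad T_0(\theta):=\int_{N/4}^N\psi(x)e(\theta\lfloor x^c\rfloor)\,dx.
\]
The function $t\mapsto\Psi(t)e(-\theta(t-\lfloor t\rfloor))$ is smooth and periodic. Hence, for $\theta\in[0,1]$, we have $\Psi(t)e(\theta\lfloor t\rfloor)=\sum_{h\in\Z}u_h(\theta)e((h+\theta)t)$ with $u_h(\theta)\ll(1+|h|)^{-3}$. We claim that, for every real $\beta$,
\[
\sum_{\substack{N/4<n\leqslant N\\n\equiv a\ (\mathrm{mod}\ W)}}e(\beta n^c)=\frac1W\int_{N/4}^Ne(\beta x^c)\,dx+O\big((1+|\beta|)^{1/2}N^{c/2}\big).
\]
If $|\beta|WN^{c-1}\leqslant1/4$, then the error is $O(1)$ by \cite[Lemma 4.8]{Ti86}. Otherwise the integral term is $O(1)$, and the sum is $O(|\beta|^{1/2}N^{c/2}+N^{1/2})$ by van der Corput's second derivative test \cite[Theorem 5.9]{Ti86}. This proves the claim, and it follows that $T-T_0\ll WN^{c/2}$.

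We may write $T_0(\theta)=\sum_{y\leqslant r}\varrho(y)e(\theta y)$, where $0\leqslant\varrho(y)\ll N^{1-c}$ for all $y\geqslant 0$, where $\varrho(y)=0$ for $y<0$, and where $\varrho(y)\gg N^{1-c}$ for $r/4\leqslant y\leqslant r-1$. Since the integers $\lfloor n^c\rfloor$ are distinct, Parseval's identity gives $\int_0^1(|T|^2+|T_0|^2)\ll W^2N$. Therefore
\[
\int_0^1T(\theta)^3e(-r\theta)\,d\theta=\sum_{y_1+y_2+y_3=r}\varrho(y_1)\varrho(y_2)\varrho(y_3)+O(W^3N^{1+c/2}).
\]
The main term is $\gg r^2N^{3-3c}=N^{3-c}$. The error term is $o(N^{3-c})$, since $c<4/3$.
\end{proof}

\subsection{Systems of power sums}
Now let $F_r(\bx)=\sum_{l=1}^dx_l^{c_r}$, where $c_1,\dots,c_m>1$ are distinct. The columns of $DF$ are the vectors $\Gamma(x_l)$, where
\[
\Gamma(x):=(c_rx^{c_r-1})_{r\leqslant m}.
\]
By Descartes' rule of signs, a non-trivial combination of $n$ distinct real powers of $x$ has at most $n-1$ positive zeros. In particular, all the $m$-by-$m$ minors of $DF$ are non-zero at a point with distinct coordinates. The slope vector is determined by
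\begin{equation}
\label{eq:slope}
\Gamma(x_i)+\sum_{l\notin\{i,j\}}\alpha^{ij}_l\,\Gamma(x_l)=\mathbf 0.
\end{equation}
We will use the fact that analytic functions on an interval are linearly dependent if and only if their Wronskian vanishes identically. Thus, along an arc on which $x_i$ and $F$ are constant, the determinant (\ref{eq:wronskian}) vanishes identically if and only if $1$ and the components of $\ba^{ij}$ are linearly dependent.

\begin{Lemma}
\label{lem:twistedtwo}
Let $m=2$ and $c_1>c_2>1$. If $\bx\in(0,\infty)^4$ has distinct coordinates, then the level surface of $F$ through $\bx$ contains twisted points arbitrarily close to $\bx$.
\end{Lemma}
\begin{proof}
Put $\bb=F(\bx)$. By analyticity, it suffices to show that none of the determinants (\ref{eq:wronskian}) vanishes identically on the surface near $\bx$. Suppose that one does. By symmetry we may take $(i,j)=(4,3)$.

The function $v\mapsto2v^{c_2/c_1}+(b_1-2v)^{c_2/c_1}$ is strictly concave. So there are at most two values of $u$ for which the equations
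\begin{equation}
\label{eq:exceptional}
2u^{c_r}+y^{c_r}=b_r\qquad(r=1,2)
\end{equation}
have a common solution $y\geqslant0$. Moving $\bx$ slightly along the surface, we may assume that $u:=x_4$ is not one of them.

Consider the set of $\by\in(0,\infty)^3$, with coordinates not all equal, for which $F(\by,u)=\bb$. This is a real analytic curve. Let $\cK$ be its connected component through $(x_1,x_2,x_3)$. Write $[x,y]=\det(\Gamma(x),\Gamma(y))$; for $x,y>0$, this vanishes only if $x=y$. By (\ref{eq:slope}) and our supposition, there are constants $k_0,k_1,k_2$, not all zero, such that
\begin{equation}
\label{eq:relation}
k_0[y_1,y_2]-k_1[u,y_2]+k_2[u,y_1]=0
\end{equation}
on $\cK$ near $(x_1,x_2,x_3)$. By analytic continuation, (\ref{eq:relation}) holds on the closure of $\cK$.

Follow $\cK$ from $(x_1,x_2,x_3)$ for as long as the coordinates stay distinct. The tangent vector is $([y_2,y_3],[y_3,y_1],[y_1,y_2])$. So the smallest and largest coordinates move strictly monotonically in one direction, while the middle one moves in the other. At one end of the arc, therefore, we reach a point of $\cK$ at which the two smallest coordinates coincide. The transposition of those two coordinates fixes this point, and hence it preserves $\cK$. At the other end there are two possibilities.

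\medskip
\noindent\textbf{Case 1: we reach a point of $\cK$ at which the two largest coordinates coincide.}
Then $\cK$ is invariant under all permutations. The repeated values at the two ends of the arc are different, so $\cK$ has a point with $y_1=y_2\neq u$. At this point (\ref{eq:relation}) gives $k_1=k_2$. Summing (\ref{eq:relation}) over the cyclic permutations of $(x_1,x_2,x_3)$ now gives
\[
k_0([x_1,x_2]+[x_2,x_3]+[x_3,x_1])=0.
\]
The expression in round brackets is the determinant of the three vectors $(1,\Gamma(x_l))$, which is non-zero by Descartes' rule. So $k_0=0$ and $k_1\neq0$. But then $[u,x_1]=[u,x_2]=[u,x_3]$, which contradicts Descartes' rule.

\medskip
\noindent\textbf{Case 2: the smallest coordinate tends to zero.}
The indices $1$ and $2$ play symmetric roles in (\ref{eq:relation}), so we may assume that $x_1$ is one of the two smallest of $x_1,x_2,x_3$. The closure of $\cK$ then contains a point with $y_1=0$ and $y_2,y_3>0$. Here $y_2\neq u$, since (\ref{eq:exceptional}) has no solution. As $\Gamma(0)=\mathbf 0$, relation (\ref{eq:relation}) gives $k_1=0$.

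If $x_2$ is the other small coordinate, then $k_2=0$ in the same way, and so $k_0=0$ too. If not, then $\cK$ is invariant under exchanging $y_1$ and $y_3$. In that case (\ref{eq:relation}) shows that $k_0\Gamma(x_2)-k_2\Gamma(u)$ is a multiple of both $\Gamma(x_1)$ and $\Gamma(x_3)$. So this vector is zero, and $k_0=k_2=0$. Either way we have a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
By compactness, it is enough to treat ratios $R_2/R_1^{c_2/c_1}$ in a small neighbourhood of a given $\beta\in[\beta_1,\beta_2]$. The set of $0<x_1<\dots<x_s$ with $\sum_lx_l^{c_1}=1$ is connected. On it, $\sum_lx_l^{c_2}$ takes values arbitrarily close to $1$ and to $s^{1-c_2/c_1}$, and so it takes the value $\beta$ at some point. By Lemma \ref{lem:twistedtwo} we may assume that $(x_1,\dots,x_4)$ is twisted. Let $\cB$ be a small box centred at $(x_1,\dots,x_4)$.

Put $N=R_1^{1/c_1}$, and choose primes $p_l=(1+o(1))x_lN$ for $5\leqslant l\leqslant s$. The vector $\bb$ with $b_r=N^{-c_r}(R_r-\sum_{l\geqslant5}p_l^{c_r})$ lies in a fixed compact subset of $F(\operatorname{int}\cB)$. For any $\eta<1/5$, Theorem \ref{thm:main} now provides $p_1,\dots,p_4$ with $|\sum_lp_l^{c_r}-R_r|\leqslant N^{c_r-1-\eta}$ for $r=1,2$. Since $R_r\asymp N^{c_r}$, the corollary follows.
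\end{proof}

\begin{Lemma}
\label{lem:twistedmany}
If $c_1,\dots,c_m\in(1,2)$ are distinct, then almost every point of $(0,\infty)^d$ is twisted.
\end{Lemma}
\begin{proof}
Each determinant (\ref{eq:wronskian}) is a quotient of analytic functions on $(0,\infty)^d$, so it suffices to show that it is not identically zero. By symmetry we may take $(i,j)=(m+2,m+1)$. Fix $x_i=u$, and let $\by=(x_1,\dots,x_m)$ vary near a point $\by^0$ whose coordinates are distinct and different from $u$. The sums $z_r=\sum_{l\leqslant m}y_l^{c_r}$ are local coordinates there, and (\ref{eq:slope}) defines $\ba=\ba^{ij}$ as an analytic function of $\mathbf z$. Differentiating (\ref{eq:slope}) gives
\[
\sum_l\Gamma(y_l)\,d\alpha_l=-\sum_l\alpha_l\Gamma'(y_l)\,dy_l.
\]
By Descartes' rule, every $\alpha_l$ is non-zero and the vectors $\Gamma'(y_l)$ are independent. So the derivative $B$ of $\mathbf z\mapsto\ba$ at the point $\mathbf z^0$ corresponding to $\by^0$ is invertible.

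Along the arc on which $x_j=t$ and $\mathbf z=\mathbf z^0-(t^{c_r})_r$, for small $t>0$, both $x_i$ and $F$ are constant. On this arc
\[
\ba=\ba(\mathbf z^0)-B\,(t^{c_r})_{r}+O(t^2).
\]
Since the $c_r$ are distinct and less than $2$, the functions $1,\alpha_1,\dots,\alpha_m$ of $t$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
Let $\mathcal G$ be the image under $F$ of the set of twisted points. It is open. By Sard's theorem, almost every value of $F$ is a regular value. By Lemma \ref{lem:twistedmany} and Fubini's theorem in local coordinates, almost every regular value in the image of $F$ lies in $\mathcal G$. A compact subset of $\mathcal G$ is a finite union of compact subsets of sets $F(\operatorname{int}\cB)$, where each $\cB$ is a closed box of twisted points. Apply Theorem \ref{thm:main} to each of these boxes.
\end{proof}

\subsection{Cones}

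\begin{proof}[Proof of Corollary \ref{cor:curves}]
Take $F_r(\bx)=x_{r+2}-x_1\gamma_r(x_2/x_1)$. By Theorem \ref{thm:main} with $\bb=\mathbf 0$, it is enough to find a twisted point of the form $\frac12(1,t,\gamma_1(t),\dots,\gamma_m(t))$.

On the cone $F=\mathbf 0$, each ratio $\tau=x_j/x_i$ is a non-constant analytic function of $t$. Restrict $t$ to an interval on which none of these functions has a critical point. Then every pair $(x_i,x_j)$ gives local coordinates on the cone, so every $m$-by-$m$ minor of $DF$ is non-zero. The remaining coordinates have the form $x_i\boldsymbol\phi(\tau)$, where $1,\tau,\phi_1,\dots,\phi_m$ are linearly independent. Thus $\ba^{ij}=\boldsymbol\phi(\tau)-\tau\boldsymbol\phi'(\tau)$. Its derivative $-\tau\boldsymbol\phi''(\tau)$ has linearly independent components, and so (\ref{eq:wronskian}) holds for all $t$ outside a discrete set.
\end{proof}

\appendix

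\section{Gowers norms in short intervals}
\label{app:gowers}

Let $k\geqslant2$. For $g:[M]^k\to\mathbb C$, the box norm is defined by
\[
\|g\|_\Box^{2^k}:=\E\prod_{\sigma\in\{0,1\}^k}\mathsf C^{\sigma_1+\dots+\sigma_k}g(u_1^{(\sigma_1)},\dots,u_k^{(\sigma_k)}),
\]
where $\mathsf C$ is complex conjugation and the variables are independent and uniform on $[M]$. This is a norm, and real functions $g_\sigma$ satisfy the Gowers--Cauchy--Schwarz inequality
\begin{equation}
\label{eq:GCS}
\Big|\E\prod_{\sigma}g_\sigma(u_1^{(\sigma_1)},\dots,u_k^{(\sigma_k)})\Big|\leqslant\prod_\sigma\|g_\sigma\|_\Box.
\end{equation}
For both facts see \cite[Appendix B]{GT10}. The quantity $\Box_y^k(f)^{1/2^k}$ is the box norm of $\mathbf u\mapsto f(y+u_1+\dots+u_k)$.

For an interval $J$ and a real function $f$, let $S_J(f)$ denote the sum of $\prod_\sigma(f1_J)(x+\sigma\cdot\mathbf h)$ over all $(x,\mathbf h)\in\Z^{k+1}$. The Gowers norm on $J$ is given by $\|f\|_{U^k(J)}^{2^k}=S_J(f)/S_J(1)$. We use the following result, in which $\Lambda$ is the von Mangoldt function.

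\begin{Theorem}[{\cite[Theorem 1.3(i)]{MRSTT}}]
\label{thm:MRSTT}
Fix $k\geqslant1$, $\varepsilon_0>0$ and $B>0$. Let $W=\prod_{p\leqslant w}p$, let $X$ be large enough in terms of $w$, and suppose that $X^{1/3+\varepsilon_0}\leqslant Y\leqslant X^{1-\varepsilon_0}$. Then
\[
\max_{\substack{a\in[W]\\(a,W)=1}}\Big\|\frac{\varphi(W)}W\Lambda(W\cdot+a)-1\Big\|_{U^k(x,x+Y]}=o_{w\to\infty}(1)
\]
for all $x\in[X,2X]$ outside a set of measure $O(X(\log X)^{-B})$.
\end{Theorem}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
First we remove $\psi$. Expand $\Psi$ as a Fourier series. The coefficients decay rapidly and $\lambda_a\ll\log N$, so the frequencies with $|h|>N^{1/10}$ contribute $o(1)$ to $f_a$. For the other frequencies, the phase $h(W(y+u)+a)^c$ differs on $[1,kM]$ from a quadratic polynomial in $u$ by $O(|h|N^{c-3}W^3M^3)=O(N^{-1/3})$. Multiplication by a quadratic phase does not change the box norm, since $k\geqslant3$. So the triangle inequality gives
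\[
\Box_y^k(f_a)\ll\Box_y^k(\lambda_a-1)+o(1).
\]
Next we replace $\Lambda'$ by $\Lambda$ in the definition of $\lambda_a$. There are $O(N^{1/2})$ proper prime powers of size $O(N)$, so this changes the average over $y$ by $O(N^{-1/2+o(1)})$.

Finally we claim that $\Box^k_y(f)\ll\|f\|_{U^k(J)}^{2^k}$ for any real $f$, where $J=(y,y+kM]$. Regard $f1_J$ as a function on $\Z/q\Z$, with $q=4kM$. In the sum defining $M^{2k}\Box^k_y(f)$, fix one pair $(u_r^{(0)},u_r^{(1)})$. The sum over the remaining variables is a sum of squares. So we may enlarge the range of each pair in turn to $(\Z/q\Z)^2$. The enlarged sum equals $q^{k-1}S_J(f)$, and $S_J(1)\asymp M^{k+1}$. This proves the claim.

Now apply Theorem \ref{thm:MRSTT}, with $Y=kM$, $\varepsilon_0=\kappa/3$ and $B=2^k+1$, to $O(1)$ values of $X\asymp N/W$. The norm in that theorem depends only on $\lfloor x\rfloor$. For the exceptional $y$ we use the trivial bound $O((\log N)^{2^k})$.
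\end{proof}

\section{The sieve majorant}
\label{app:sieve}

This is the Goldston--Y{\i}ld{\i}r{\i}m computation, as presented in \cite{CFZ14} and \cite[Appendix D]{GT10}. We recall it in order to show that it is uniform in the shifts.

\begin{proof}[Proof of Proposition \ref{prop:majorant}]
Fix a smooth function $\chi:\R\to[0,1]$, supported on $[-1,1]$, with $\chi(0)=1$. Put $c_\chi=\int_0^\infty\chi'(x)^2\,dx$ and $D=N^{\kappa/(10t_0)}$. With $\mu$ now denoting the M\"obius function, define
\[
\nu_a^\flat(y):=\frac{\varphi(W)\log D}{Wc_\chi}\Big(\sum_{n\mid Wy+a}\mu(n)\chi\Big(\frac{\log n}{\log D}\Big)\Big)^2,\qquad\nu_a:=\frac{1+\nu_a^\flat}2.
\]
If $Wy+a$ is a prime exceeding $D$ then the inner sum is $1$, and so $\lambda_a\ll\nu_a$. The upper bound on $\nu_a$ follows from the divisor bound. It suffices to prove the correlation estimate for $\nu_a^\flat$.

Expand the product. There are at most $D^{2t}$ tuples of divisors, and each gives a condition on $\xi$ to a modulus at most $D^{2t}$. So, at a cost of $O(D^{4t}N^{-\kappa}(\log N)^t)=o(1)$, we may treat $\xi$ as exactly uniform to every modulus. Distinct primes then give independent conditions. A prime $p\leqslant w$ divides none of the numbers $W(y_l+\xi(S_l))+a_l$. A prime $p>w$ divides each of them with probability $1/p$, and any two of them with probability $1/p^2$. This holds whatever the $y_l$ and $a_l$ are, because the indicator vectors of two distinct non-empty sets are linearly independent over $\mathbb F_p$.

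Write $\chi(x)=\int_\R g(\tau)e^{-(1+i\tau)x}\,d\tau$, where $g$ decays rapidly. Put $z_l=(1+i\tau_l)/\log D$ and $z_l'=(1+i\tau_l')/\log D$. The expectation of the product of the $t$ squared sums becomes
\[
\int_{\R^{2t}}\prod_{p>w}E_p\prod_{l=1}^tg(\tau_l)g(\tau_l')\,d\tau_l\,d\tau_l',\qquad E_p=(1+O(p^{-2}))\prod_{l=1}^t\frac{(1-p^{-1-z_l})(1-p^{-1-z_l'})}{1-p^{-1-z_l-z_l'}}.
\]
The Euler product is always $O((\log D)^{3t})$, so we may restrict to $|\tau_l|,|\tau_l'|\leqslant(\log D)^{1/2}$. In this range $\zeta(1+z)=(1+o(1))/z$ for each of $z=z_l,z_l',z_l+z_l'$. Hence, if $w$ grows slowly enough,
\[
\prod_{p>w}E_p=(1+o(1))\Big(\frac W{\varphi(W)\log D}\Big)^t\prod_{l=1}^t\frac{(1+i\tau_l)(1+i\tau_l')}{2+i\tau_l+i\tau_l'}.
\]
The proposition now follows from the identity
\[
\iint_{\R^2}\frac{(1+i\tau)(1+i\tau')}{2+i\tau+i\tau'}g(\tau)g(\tau')\,d\tau\,d\tau'=\int_0^\infty\chi'(x)^2\,dx=c_\chi.\qedhere
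\]
\end{proof}

\end{document}
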